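\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[The degree of vector-valued mean field equations]
{A Weyl--Kac formula for the degree of vector-valued mean field equations on a compact surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Leray--Schauder degree of the Toda system on a compact surface for all non-critical values of the parameters. The coupling matrix may be any symmetrizable generalized Cartan matrix, and the singular sources are arbitrary. This covers the Toda systems of all simple Lie algebras, the affine Toda systems, and the sinh-Gordon and Tzitz\'eica equations. The generating function of the degree is a product of Weyl--Kac numerators. We also prove the a priori estimates that the degree requires, and deduce an existence theorem.
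\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a closed connected surface of area one, not necessarily orientable. Li, Liu and Yang \cite{LLY} proved sharp Moser--Trudinger inequalities for sections of a vector bundle over $M$, intended as a tool for equations from geometry and physics. For the trivial bundle with Euclidean fibre $V$, the weak form of their inequality is
\begin{equation}\label{MT}
\log\int_Me^{|U|}dV_g\le\frac1{16\pi}\int_M|\nabla U|^2dV_g+C,
\qquad \int_MU\,dV_g=0 .
\end{equation}
Given nonzero vectors $\beta_1,\dots,\beta_n\in V$, smooth positive functions $h_i$ and numbers $\rho_i>0$, it shows that
\[
\frac1{8\pi}\int_M|\nabla U|^2dV_g-\sum_{i=1}^n\frac{2\rho_i}{|\beta_i|^2}
\log\int_Mh_ie^{\langle\beta_i,U\rangle}dV_g
\]
has a minimizer among maps of mean zero when $\sum\rho_i<1$. At a critical point, the functions $u_i=\langle\beta_i,U\rangle$ solve the vector-valued mean field equation
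\begin{equation}\label{toda}
-\Delta_gu_i=4\pi\sum_{j=1}^na_{ij}\rho_j
\left(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}dV_g}-1\right),
\qquad\int_Mu_i\,dV_g=0,
\end{equation}
with $a_{ij}=2\langle\beta_i,\beta_j\rangle/|\beta_j|^2$. When $A=(a_{ij})$ is a Cartan matrix this is the Toda system, which arises in non-abelian Chern--Simons theory and in the geometry of holomorphic curves. For $SU(n+1)$ the functional is bounded below exactly when all $\rho_i\le1$ \cite{JW}; see \cite{LiLi,JLW} for minimizers in the borderline case. Beyond this range minimization fails, and the basic problem is to compute the Leray--Schauder degree of \eqref{toda}. Note that the parameters usually called $\rho_i$ are $4\pi$ times ours.

For $n=1$ the degree was introduced by Y.~Y.~Li \cite{Li} and computed by Chen and Lin \cite{CL1,CL2}; see also \cite{Ma}. Lin and Zhang \cite{LZ} treated a class of systems with $a_{ij}\ge0$. The Toda case is harder, because bubbles of different components can collide and form towers. The formulas known to us concern $n=2$, when one of the two parameters has crossed at most one critical value. They are due to Lee, Lin, Wei and Yang \cite{LLWY} and Lee, Lin, Yang and Zhang \cite{LLYZ} for Toda systems, and to Jevnikar, Wei and Yang \cite{JWY} for the sinh-Gordon equation. Parity results are in \cite{MR}. For $SU(3)$ and positive genus, existence was proved by a min-max method in \cite{BJMR}.

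In this paper we compute the degree in every rank and for all non-critical parameters. We make two assumptions.

First, $A$ is a \emph{symmetrizable generalized Cartan matrix}: $a_{ii}=2$, the other entries are nonpositive integers, and $(\kappa_ia_{ij})$ is symmetric for some $\kappa_1,\dots,\kappa_n>0$. This symmetric matrix need not be positive or invertible.

Second, the $h_i$ are smooth and positive outside a finite set $S$. In an isothermal coordinate $z$ centred at $p\in S$, the function $h_i$ is $|z|^{2\gamma_i(p)}$ times a smooth positive function, where $\gamma_i(p)>-1$. This is the usual way of writing the system with Dirac sources on $S$.

Let $\mathfrak g(A)$ be the Kac--Moody algebra of $A$, with simple roots $\alpha_j$, coroots $\alpha_i^\vee$ and Weyl group $W$, where $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$ as in \cite{Kac}. Let $\ell$ be the length function of $W$. We identify $\sigma\in\R^n$ with $\sum\sigma_j\alpha_j$ and write $x^\sigma=x_1^{\sigma_1}\cdots x_n^{\sigma_n}$. For $\gamma\in(-1,\infty)^n$, take a real weight $\mu=\mu_\gamma$ with $\langle\mu,\alpha_i^\vee\rangle=1+\gamma_i$, and set
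\begin{equation}\label{numerator}
N_\gamma(x)=\sum_{w\in W}(-1)^{\ell(w)}x^{\mu-w\mu}.
\end{equation}
This is a formal series with nonnegative real exponents and constant term $1$. Inequalities between vectors are meant in every coordinate. Our main result is the following.

\begin{theorem}\label{main}
There is a relatively closed set $\Gamma\subset(0,\infty)^n$, depending only on $A$ and the $\gamma(p)$, with the following properties.
\begin{enumerate}
\item Every bounded part of $\Gamma$ is covered by finitely many hyperplanes of the form
\[
\rho_i=k+\sum_{p\in S}\big(\mu_{\gamma(p)}-w_p\mu_{\gamma(p)}\big)_i,
\qquad k\in\Z,\quad w_p\in W.
\]
\item For $\rho\notin\Gamma$, the solutions of \eqref{toda} form a compact subset of $C(M,\R^n)$.
\item For $\rho\notin\Gamma$, the Leray--Schauder degree of \eqref{toda} is $d(\rho)=\sum_{\sigma<\rho}c(\sigma)$, where
\begin{equation}\label{formula}
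\sum_\sigma c(\sigma)x^\sigma=N_0(x)^{\chi(M)-|S|}\prod_{p\in S}N_{\gamma(p)}(x).
\end{equation}
\end{enumerate}
\end{theorem}

For $n=1$ we have $N_\gamma=1-x^{1+\gamma}$, and \eqref{formula} is the formula of Chen and Lin.

Let $\N=\{0,1,2,\dots\}$. For $\gamma\in\N^n$, let $L(\gamma)$ be the irreducible $\mathfrak g(A)$-module whose highest weight $\Lambda$ has $\langle\Lambda,\alpha_i^\vee\rangle=\gamma_i$, and let $\ch_\gamma(x)=\sum_\sigma\dim L(\gamma)_{\Lambda-\sigma}\,x^\sigma$ be its character.

\begin{corollary}\label{integer}
Suppose that $\gamma(p)\in\N^n$ for all $p\in S$; the set $S$ may be empty. For each $k\in\N^n$, the degree is defined and has a constant value $d_k$ on the box $k_i<\rho_i<k_i+1$, and
\[
\sum_{k\in\N^n}d_kx^k=
\frac{\prod_{\alpha>0}(1-x^\alpha)^{\chi(M)\mult\alpha}}{(1-x_1)\cdots(1-x_n)}
\prod_{p\in S}\ch_{\gamma(p)}(x),
\]
where $\alpha$ runs over the positive roots of $\mathfrak g(A)$.
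\end{corollary}

\begin{corollary}\label{existence}
If in addition $\chi(M)\le0$, then $d_k\ge\prod_i\binom{k_i-\chi(M)}{k_i}\ge1$. Hence \eqref{toda} has a solution whenever no $\rho_i$ is an integer.
\end{corollary}

Here are two examples, with $S=\emptyset$ and $\chi=\chi(M)$. For $SU(n+1)$,
\[
\sum_k d_kx^k=\prod_{i}(1-x_i)^{\chi-1}\prod_{i<j}(1-x_ix_{i+1}\cdots x_j)^{\chi}.
\]
For $n=2$ and $a_{12}=a_{21}=-2$ we have $u_2=-u_1$, so \eqref{toda} is the sinh-Gordon equation, and
\[
\sum_k d_kx^k=\frac1{(1-x_1)(1-x_2)}
\Big(\sum_{l\in\Z}(-1)^lx_1^{l(l+1)/2}x_2^{l(l-1)/2}\Big)^{\chi}.
\]
The Tzitz\'eica equation is the case $a_{12}=-1$, $a_{21}=-4$. For $n=2$ and $S=\emptyset$, the coefficient of $x_1$ in Corollary \ref{integer} is
$(1-x_2)^{\chi-1}\big(1-\chi(1+x_2+\dots+x_2^{-a_{21}})\big)$, in agreement with \cite{LLWY,JWY}.

The same formula holds for the Dirichlet problem, and in particular on smooth bounded planar domains.

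\begin{theorem}\label{dirichlet}
Let $M$ be a compact connected surface with nonempty smooth boundary, and let $S$ lie in its interior. Then Theorem \ref{main} and its corollaries hold for
\[
-\Delta_gu_i=4\pi\sum_ja_{ij}\rho_j\frac{h_je^{u_j}}{\int_Mh_je^{u_j}dV_g}
\quad\text{in }M,\qquad u_i=0\quad\text{on }\partial M.
\]
\end{theorem}

The proof does not construct any bubbling solution. Instead of prescribing the masses $\rho_i$, we prescribe the multipliers $\lambda_i=\rho_i/\int h_ie^{u_i}$ and make them small. All the mass then concentrates at points, and we let $c(\sigma)$ be the algebraic number of solutions whose mass is close to $\sigma$. A homotopy gives $d(\rho)=\sum_{\sigma<\rho}c(\sigma)$.

Next we multiply the $h_i$ by $e^{Tf}$, where $f$ is a Morse function and $T$ is large. The mass moves near the critical points of $f$, and $\sum c(\sigma)x^\sigma$ splits into one factor for each of them. The factor at a maximum is anti-invariant under $W$, and its exponents satisfy the Pohozaev identity. These two facts force it to be $N_\gamma$. This step copies Kac's proof of the character formula \cite[\S10.4]{Kac}, with the Pohozaev identity in place of the Casimir operator. The factors at saddles and minima are found by changing $f$.

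Compactness was known in many cases: see \cite{BM,LS,BT} for $n=1$, \cite{JLW,LWYZ} for finite type in rank two, \cite{LYZ} for types $A_n,B_n,C_n,G_2$, and \cite{JWYZ,CWYZ} for some affine systems. The use of monodromy and the relation between local masses and the Weyl group come from these works, especially \cite{LWYZ,LYZ}. We estimate the holonomy of an almost flat connection along the blowing up sequence itself. This needs no classification of entire solutions and works for every $A$.

At a maximum of $f$ we reduce to radial solutions, as Lin \cite{Lin} did for the scalar equation on the sphere. We use the following classical property of the fixed point index; see \cite{Ra,IV}.

\begin{theoremA}
Let the circle act continuously on a Banach space $Y$ by linear isometries, with fixed subspace $Y_0$. Let $F:Y\to Y$ be completely continuous and equivariant. Let $U$ be an invariant open set in which the fixed points of $F$ form a compact set. Then $\ind(F,U)=\ind(F|_{Y_0},U\cap Y_0)$.
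\end{theoremA}

Section 2 fixes notation. Section 3 contains the blowing up analysis. In Section 4 we prove compactness and define $c(\sigma)$. In Section 5 we prove the factorization and compute the factor at a maximum. The proofs are completed in Section 6, and the holonomy estimate is proved in the Appendix.

\section{Preliminaries}

We write $|\sigma|=\sum|\sigma_i|$, and $e_i$ for the standard basis of $\R^n$. For a vector $\nu=(\nu_i)$ of positive measures, $|\nu|=\sum\nu_i$. Discs in $\mathbb C$ are denoted by $B_r(z)$, with $B_r=B_r(0)$, and $d^2z$ is Lebesgue measure. We pass to subsequences without changing notation.

Fix $\gamma\in(-1,\infty)^n$ and put $\mu_i=1+\gamma_i$. The group $W$ acts affinely on $\R^n$ by $w\cdot\sigma=\mu-w(\mu-\sigma)$. The simple reflections act by
\begin{equation}\label{reflection}
s_i\cdot\sigma=\sigma+\big(\mu_i-(A\sigma)_i\big)e_i .
\end{equation}
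Thus $w\cdot(\sigma+\Z^n)=w\cdot\sigma+\Z^n$, and $w\cdot0\in\Z^n$ if $\gamma\in\N^n$. If $\ell(s_iw)>\ell(w)$, then $w^{-1}\alpha_i^\vee$ is a positive coroot \cite[Lemma 3.11]{Kac}, and
$s_iw\cdot0-w\cdot0=\langle\mu,w^{-1}\alpha_i^\vee\rangle e_i$. Hence
\[
w\cdot0\ge0,\qquad|w\cdot0|\ge\ell(w)\min_i\mu_i .
\]
In particular $w\mapsto w\cdot0$ is injective. So $N_\gamma$ belongs to the ring of series with integer coefficients whose exponents form a locally finite subset of $[0,\infty)^n$. In this ring, every series with constant term $1$ is invertible.

The quadratic function in the Pohozaev identity is
\[
Q_\gamma(\sigma)=\sum_i\kappa_i\sigma_i\big(2\mu_i-(A\sigma)_i\big).
\]
It satisfies
\begin{equation}\label{line}
Q_\gamma(\sigma+te_i)=Q_\gamma(\sigma)+2\kappa_it\big(\mu_i-(A\sigma)_i-t\big).
\end{equation}
So if $Q_\gamma(\sigma)=0$, its only zeros on the line $\sigma+\R e_i$ are $\sigma$ and $s_i\cdot\sigma$. Also
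\begin{equation}\label{fast}
\sigma\ge0,\ \sigma\ne0,\ Q_\gamma(\sigma)=0
\quad\Longrightarrow\quad (A\sigma)_i\ge2\mu_i\ \text{ for some }i .
\end{equation}

Let $F$ be a completely continuous self-map of a Banach space, and let $U$ be an open set in which the fixed points of $F$ form a compact set. Then $\ind(F,U)$ denotes the Leray--Schauder degree of $I-F$ on a small neighbourhood of that set. We use its additivity, product, commutativity and homotopy properties \cite{GD}. In a homotopy the open set may vary, provided that the pairs (parameter, fixed point) form a compact subset of an open set of pairs.

Finally we recall the inequality of Brezis and Merle \cite{BM}, which is a consequence of Jensen's inequality. If $\nu$ is a positive measure on $B_1$ of mass at most $\eps$, then
\begin{equation}\label{BMineq}
\int_{B_1}\exp\Big(\frac1\eps\int\big|\log|z-\zeta|\big|\,d\nu(\zeta)\Big)d^2z\le C
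\end{equation}
with an absolute constant $C$.

\section{Blowing up analysis}

This section is local. Let $\Omega$ be a disc centred at $0$. Consider smooth maps $v^k:\Omega\setminus\{0\}\to\R^n$ such that $v_i^k-2\gamma_i\log|z|$ extends continuously to $\Omega$. We call the sequence \emph{admissible of weight $\gamma$} if
\begin{equation}\label{local}
-\Delta v_i^k=4\pi\sum_ja_{ij}e^{v_j^k}-4\pi\gamma_i\delta_0+g_i^k\quad\text{in }\Omega,
\end{equation}
and, with $C$ independent of $k$,
\begin{equation}\label{bounds}
|g_i^k|\le C,\qquad\int_\Omega e^{v_i^k}\le C,\qquad
\int_{B_r(z)}|\nabla v_i^k|\le Cr\quad\text{for all }B_r(z)\subset\Omega .
\end{equation}
Near a point other than $0$, such a sequence is admissible of weight $0$. If $r_k\to0$, then $v^k_i(r_kz)+2\log r_k$ is admissible of weight $\gamma$ on every fixed disc centred at $0$.

We may assume that $\nu_i^k=e^{v_i^k}d^2z$ converges weakly to a measure $\nu_i$. The vector $\sigma=\nu(\{0\})$ is the \emph{local mass}. Let $\Sigma(\gamma)$ consist of $0$ and the local masses of all admissible sequences of weight $\gamma$.

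Let $\delta<1/4$ and $\overline B_{2\delta}\subset\Omega$. On $B_\delta$ we can write
\begin{equation}\label{repr}
v_i^k(z)=2\gamma_i\log|z|-2\sum_ja_{ij}\int_{B_{2\delta}}\log|z-\zeta|\,d\nu_j^k(\zeta)
+\phi_i^k(z)+c_i^k,
\end{equation}
where $\phi_i^k$ is bounded in $C^1(\overline B_\delta)$ and the constants $c_i^k$ are bounded above. Indeed, on $B_{2\delta}$ the function $\phi_i^k+c_i^k$ has bounded Laplacian and its gradient is bounded in $L^1$. The bound on $c_i^k$ follows from Jensen's inequality and the mass bound.

\begin{lemma}\label{small}
There is $\eps_0=\eps_0(A,\gamma)>0$ such that, if $|\sigma|<\eps_0$, then $e^{v_i^k}\le C|z|^{2\gamma_i}$ near $0$. In particular $\sigma=0$.
\end{lemma}

\begin{proof}
Choose $\delta$ with $|\nu|(\overline B_{2\delta})<\eps_0$. If $\eps_0$ is small, then \eqref{BMineq}, \eqref{repr} and H\"older's inequality bound $e^{v_i^k}$ in $L^b(B_\delta)$ for some $b>1$. The integrals in \eqref{repr} are then bounded on $B_{\delta/2}$.
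\end{proof}

Thus $\nu$ has finitely many atoms. Away from the atoms and from $0$, the gradients $\nabla v_i^k$ are locally bounded. So on that set each $v_i^k$ either converges locally uniformly to a function $v_i$, or tends locally uniformly to $v_i\equiv-\infty$. In the second case we say that the $i$-th component \emph{vanishes}. In both cases $\nu_i$ is the sum of its atoms and of $e^{v_i}d^2z$.

The next lemma follows the symmetrization argument of \cite{OS} and an observation of \cite{BaMa}.

\begin{lemma}\label{poho}
Every $\sigma\in\Sigma(\gamma)$ satisfies $Q_\gamma(\sigma)=0$. If the local mass of an admissible sequence is nonzero, then some component vanishes.
\end{lemma}

\begin{proof}
Let $\xi\ge0$ be a smooth cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $X(z)=\xi(|z|/r)z$, with $2r<\delta$. Since $Xe^{v_i^k}\in W^{1,1}$, we have $\int(\dv X+X\cdot\nabla v_i^k)\,d\nu_i^k=0$. We insert \eqref{repr}, multiply by $\kappa_i$ and sum over $i$. As $\kappa_ia_{ij}$ is symmetric,
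\begin{multline*}
\sum_i\kappa_i\int\big(\dv X+2\gamma_i\xi(|z|/r)+X\cdot\nabla\phi_i^k\big)d\nu_i^k\\
=\sum_{i,j}\kappa_ia_{ij}\iint_{B_{2\delta}\times B_{2\delta}}
\frac{(X(z)-X(\zeta))\cdot(z-\zeta)}{|z-\zeta|^2}\,d\nu_i^k(z)\,d\nu_j^k(\zeta).
\end{multline*}
The kernel on the right equals $1$ on $B_r\times B_r$, and elsewhere it is bounded by $Cr/\max(|z|,|\zeta|)$. Letting $k\to\infty$ and then $r\to0$ gives $Q_\gamma(\sigma)=0$.

If $\sigma\ne0$, choose $i$ as in \eqref{fast}. Suppose that the $i$-th component does not vanish. By \eqref{local}, the circular means of its limit satisfy
\[
r\bar v_i'(r)\to2\gamma_i-2(A\sigma)_i<-2\qquad(r\to0).
\]
By Jensen's inequality $e^{v_i}$ is not integrable near $0$, a contradiction.
\end{proof}

We now prove that local masses are quantized. The point is that, at the outermost scale of concentration, only a subsystem of finite type is active.

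\begin{proposition}\label{quant}
Every $\sigma\in\Sigma(\gamma)$ lies in $w\cdot0+\Z^n$ for some $w\in W$ with $\ell(w)\le C(A,\gamma)(1+|\sigma|)$. In particular $\Sigma(\gamma)$ is locally finite, and $\Sigma(\gamma)\subset\N^n$ if $\gamma\in\N^n$.
\end{proposition}

\begin{proof}
We run the following argument first for $\gamma=0$, and then for general $\gamma$. Fix $\eps=\eps(A,\gamma)>0$ with $2\eps<\min\{\eps_0(A,0),\eps_0(A,\gamma)\}$, and small enough for Step 2. Let $\ell_0$ bound the lengths of the elements of all finite subgroups of the form $W_J=\langle s_j:j\in J\rangle$. We prove by induction on $l$ that, if $|\sigma|\le l\eps$, then $w$ can be found with $\ell(w)\le l\ell_0$. This is trivial for $\sigma=0$. So we assume $\sigma\ne0$, and hence $|\sigma|>2\eps$.

\emph{Step 1: rescaling.} Choose $\delta$ with $|\nu|(\overline B_{2\delta})<|\sigma|+\eps$. If $\gamma\ne0$, define $r_k\to0$ by
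\begin{equation}\label{scale}
|\nu^k|(B_{r_k})=|\sigma|-\eps .
\end{equation}
If $\gamma=0$, take instead a disc $B_{r_k}(z_k)\subset B_\delta$ of least radius with mass $|\sigma|-\eps$. Then $r_k\to0$ and $z_k\to0$. We translate the sequence so that $z_k=0$. This does not change $\nu$, and \eqref{scale} holds again. In both cases $\nu_i^k(B_{r_k})\le\sigma_i+o(1)$ for all $i$, so for large $k$
\begin{equation}\label{neck}
|\nu^k(B_{r_k})-\sigma|<2\eps,\qquad|\nu^k|(B_{2\delta}\setminus B_{r_k})<2\eps .
\end{equation}

Consider $\tilde v_i^k(z)=v_i^k(r_kz)+2\log r_k$ on $B_3$. Let $P$ consist of $0$ and the atoms of its limit measure, and let $\sigma^a$ be the mass at $a\in P$. By \eqref{neck} and Lemma \ref{small}, $P\subset\overline B_1$. By \eqref{scale}, $|\sigma^0|\le|\sigma|-\eps$, so the induction hypothesis applies to $\sigma^0$. Moreover
\begin{equation}\label{others}
\sigma^a\in\Z^n\qquad\text{for }a\ne0 .
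\end{equation}
For $\gamma=0$ this follows from the induction hypothesis, since the minimality of $r_k$ gives $|\sigma^a|\le|\sigma|-\eps$. For $\gamma\ne0$ it follows from the case $\gamma=0$. Put $\sigma'=\sum_{a\in P}\sigma^a$. It now suffices to prove
\begin{equation}\label{goal}
\sigma\in w\cdot\sigma'+\Z^n\qquad\text{for some $w$ with }\ell(w)\le\ell_0 .
\end{equation}

\emph{Step 2: the active components.} Let $J=\{i:(A\sigma)_i>0\}$, which is nonempty by \eqref{fast}. A subscript $J$ denotes restriction to these indices. Since $a_{ij}\le0$ for $i\ne j$, we have $\sigma_J>0$ and $A_J\sigma_J>0$. For $y\in\R^J$,
\[
\sum_{i,j\in J}\kappa_ia_{ij}y_iy_j
=\sum_{i\in J}\frac{\kappa_i(A_J\sigma_J)_i}{\sigma_i}y_i^2
-\sum_{i,j\in J,\ i<j}\kappa_ia_{ij}\sigma_i\sigma_j
\Big(\frac{y_i}{\sigma_i}-\frac{y_j}{\sigma_j}\Big)^2 .
\]
This form is positive definite. So $A_J$ is a Cartan matrix of finite type and $W_J$ is finite.

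Let $i\notin J$. By \eqref{neck}, $(A\nu^k(B_{r_k}))_i\le C(A)\eps$. For $|z|\ge2r_k$ and $|\zeta|\le r_k$ we have $\log|z-\zeta|=\log|z|+O(1)$. Hence \eqref{repr} gives, on $B_\delta\setminus B_{2r_k}$,
\[
e^{v_i^k(z)}\le C|z|^{2\gamma_i-C_1\eps}
\exp\Big(C_1\int_{B_{2\delta}\setminus B_{r_k}}\big|\log|z-\zeta|\big|\,d|\nu^k|(\zeta)\Big),
\]
where $C_1$ depends only on $A$. If $\eps$ is small, \eqref{BMineq} and \eqref{neck} bound the right side in $L^b$ for some $b>1$. Therefore
\begin{equation}\label{inactive}
\nu_i^k(B_r\setminus B_{2r_k})\le Cr^{2-2/b}\qquad(r\le\delta,\ i\notin J).
\end{equation}
Taking $r=3r_k$ shows that the $i$-th component of $\tilde v^k$ vanishes. For small fixed $r,s>0$, put
\[
\Omega_k=\overline B_r\setminus\bigcup_{a\in P}B_{sr_k}(r_ka).
\]
It follows that $\limsup_k\nu_i^k(\Omega_k)\le Cr^{2-2/b}$. Letting $r,s\to0$ we obtain
\begin{equation}\label{offJ}
\sigma_i=\sigma_i'\qquad\text{for }i\notin J .
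\end{equation}

\emph{Step 3: holonomy.} We use the compact group $\mathsf G$ and the homomorphism $\ee:\R^J\to\mathsf G$ of the Appendix, and apply Lemma \ref{holonomy} to $v_J^k$ on $\Omega_k$. By \eqref{local} and Step 2,
\[
\limsup_{k\to\infty}\int_{\Omega_k}\big|\Delta v_J^k+4\pi A_Je^{v_J^k}\big|\le Cr^{2-2/b}.
\]
The integrals of $e^{v_j^k/2}$ over the boundary circles are scale invariant. They converge to the integrals of $e^{v_j/2}$ over $\partial B_r$ and of $e^{\tilde v_j/2}$ over $\partial B_s(a)$. Since $e^{v_j}$ and $e^{\tilde v_j}$ are integrable, the Cauchy--Schwarz inequality shows that these limits tend to $0$ along suitable sequences $r\to0$ and $s\to0$.

Let $k\to\infty$, and then $r,s\to0$ along these sequences. By \eqref{local}, the flux vectors in Lemma \ref{holonomy} converge to
\[
A_J^{-1}(A\sigma-\gamma)_J,\qquad A_J^{-1}(A\sigma^0-\gamma)_J,\qquad A_J^{-1}(A\sigma^a)_J
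\]
for the outer circle, the circle about $0$, and the circle about $a\ne0$, respectively. By \eqref{others}, $\ee$ maps the vectors of the third kind to the centre of $\mathsf G$. Since $\mathsf G$ is compact, we conclude that $\ee(A_J^{-1}(A\sigma-\gamma)_J)$ and $\ee(A_J^{-1}(A\sigma'-\gamma)_J)$ are conjugate.

Replacing $\gamma_j$ by $\mu_j=1+\gamma_j$ multiplies both by the same central element. So, if
\[
y(\tau)=A_J^{-1}\big((A\tau)_j-\mu_j\big)_{j\in J},
\]
then $y(\sigma)\in wy(\sigma')+\Z^J$ for some $w\in W_J$. By \eqref{reflection}, $wy(\sigma')=y(w\cdot\sigma')$. By \eqref{offJ}, the vector $\sigma-w\cdot\sigma'$ is supported in $J$, so it equals $y(\sigma)-y(w\cdot\sigma')\in\Z^J$. This proves \eqref{goal}.
\end{proof}

\section{Counting the concentrated solutions}

Define
\[
\mathcal M=\N^n+\sum_{p\in S}\Sigma(\gamma(p)),
\]
and let $\Gamma$ be the set of $\rho\in(0,\infty)^n$ for which some $\sigma\in\mathcal M$ satisfies $\sigma\le\rho$, with $\sigma_i=\rho_i$ for at least one $i$. By Proposition \ref{quant}, $\mathcal M$ is locally finite, $\Gamma$ is relatively closed, and part (1) of Theorem \ref{main} holds.

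We need some freedom to deform the equation. By \emph{data} we mean weights $h_i$ as in Section 1, with $S$ and $\gamma(p)$ fixed, together with a symmetric kernel $K$ on $M\times M$. We require that $K$ be smooth off the diagonal, and that $K(z,\zeta)+2\log|z-\zeta|$ be smooth in isothermal charts. An example is $K=4\pi G$, where $G$ is the Green function of $-\Delta_g$ with mean zero. Any two sets of data are joined by a segment along which $K$ and $\log h_i$ vary linearly.

For $\lambda\in(0,\infty)^n$ and $u\in C(M,\R^n)$, put
\begin{equation}\label{F}
\nu_i=\lambda_ih_ie^{u_i}dV_g,\qquad m_i=\nu_i(M),\qquad
F_\lambda(u)_i=\sum_ja_{ij}\int_MK(\cdot,y)\,d\nu_j(y).
\end{equation}
The map $F_\lambda$ is completely continuous, because $h_i\in L^b$ for some $b>1$. Let
\[
t_i(u)=\log\rho_i-\log\int_Mh_ie^{u_i}dV_g .
\]
For $K=4\pi G$, the solutions of \eqref{toda} are the fixed points of $u\mapsto F_{e^{t(u)}}(u)$. The degree $d(\rho)$ is the index of this map on the whole space.

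\begin{lemma}\label{compact}
Let $u^k=F_{\lambda^k}(u^k)$, with data on a fixed segment and with masses $m^k\to m$. Along a subsequence, $\lambda^k\to\lambda\in[0,\infty)^n$, and there is $\sigma\in\mathcal M$ with $\sigma\le m$ such that:
\begin{enumerate}
\item[(a)] if $\lambda_i=0$, then $m_i=\sigma_i$;
\item[(b)] if all $\lambda_i>0$, then $u^k$ converges uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{F}, $u^k$ is bounded in $L^1$. So $\lambda^k$ is bounded, by Jensen's inequality. In an isothermal chart write $\nu_i^k=e^{v_i^k}d^2z$. Since $|\nabla_xK|\le C/\operatorname{dist}(x,y)$, the sequence $v^k$ is admissible near every point. Its weight is $\gamma(p)$ at $p\in S$, and $0$ elsewhere. Let $\sigma$ be the total mass of the atoms of the limit. Then $\sigma\le m$, and $\sigma\in\mathcal M$ because $\Sigma(0)\subset\N^n$.

By Lemma \ref{small} and \eqref{F}, $u^k$ is locally bounded away from the atoms. Hence the $i$-th component vanishes exactly when $\lambda_i=0$. This proves (a). In case (b) there are no atoms, by Lemma \ref{poho}. So $u^k$ is bounded, and hence precompact.
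\end{proof}

Taking $m^k=\rho\notin\Gamma$ proves part (2) of Theorem \ref{main}.

Let $\sigma\in\mathcal M$, and let $\eta>0$ be smaller than the distance from $\sigma$ to the rest of $\mathcal M$. By (a), when $|\lambda|$ is small no fixed point of $F_\lambda$ has $|m-\sigma|=\eta$. By (b), the fixed points with $|m-\sigma|\le\eta$ form a compact set as long as $\lambda$ stays in a compact subset of $(0,\infty)^n$. Both statements are uniform along a segment of data. Therefore
\[
c(\sigma)=\ind\big(F_\lambda,\{|m-\sigma|<\eta\}\big),\qquad|\lambda|\text{ small},
\]
is well defined, and does not depend on $\lambda$, on $\eta$ or on the data. From now on this is the meaning of $c(\sigma)$. We put $Z(x)=\sum_{\sigma\in\mathcal M}c(\sigma)x^\sigma$.

\begin{proposition}\label{sum}
If $\rho\notin\Gamma$, then $d(\rho)=\sum_{\sigma<\rho}c(\sigma)$.
\end{proposition}

\begin{proof}
By Lemma \ref{compact}(a) and the definition of $\Gamma$, the following holds for large $L$: no fixed point of any $F_\lambda$ satisfies
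\begin{equation}\label{corner}
m\le\rho,\qquad\text{with $m_i=\rho_i$ and $\lambda_i\le e^{-L}$ for some $i$}.
\end{equation}
Let $U=\{u:t_i(u)>-L\text{ for all }i\}$, and consider the homotopy
\[
u\mapsto F_{\lambda(s,u)}(u),\qquad\log\lambda_i(s,u)=(1-s)t_i(u)-sL,\qquad0\le s\le1 .
\]
On $\overline U$ we have $\lambda_i\ge e^{-L}$ and $m_i=\rho_ie^{-s(t_i+L)}\le\rho_i$. So the fixed points in $\overline U$ form a compact set, by Lemma \ref{compact}(b). None lies on $\partial U$, since it would satisfy \eqref{corner}. For the same reason, $U$ contains all the fixed points at $s=0$.

At $s=1$ we have $\lambda_i=e^{-L}$ and $U=\{m<\rho\}$. Thus $d(\rho)=\ind(F_\lambda,\{m<\rho\})$. As $L\to\infty$, the masses of these fixed points approach the finite set $\{\sigma\in\mathcal M:\sigma\le\rho\}$. Every such $\sigma$ satisfies $\sigma<\rho$, since $\rho\notin\Gamma$. Additivity of the index finishes the proof.
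\end{proof}

\section{Applications of the Pohozaev identity}

It remains to compute $Z$. Fix $R>0$. We write $Z\equiv Z'$ if two series have the same coefficients for $|\sigma|<R$. This relation is compatible with products.

Let $u=F_\lambda(u)$, and let $X$ be a smooth vector field that vanishes on $S$. The computation in Lemma \ref{poho} gives
\begin{equation}\label{global}
\sum_i\kappa_i\int(\dv X+X\log h_i)\,d\nu_i
+\frac12\sum_{i,j}\kappa_ia_{ij}\iint(X_x+X_y)K\,d\nu_i(x)\,d\nu_j(y)=0 .
\end{equation}
Here $X_x$ and $X_y$ differentiate $K(x,y)$ in the two variables. The function $(X_x+X_y)K$ is bounded, because $X$ is Lipschitz. The regularity of $h_i$ is used only near the support of $X$.

Call a Morse function $f$ on $M$ \emph{adapted} if every point of $S$ is a local maximum, and the critical points $p$ are the centres of disjoint isothermal charts $\{|z|<2\}$ in which
\[
f=f(p)+q_p(z),\qquad q_p\in\{-|z|^2,\ \operatorname{Re}z^2,\ |z|^2\}.
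\]
Any Morse function with at least $|S|$ local maxima can be made adapted without changing its numbers of critical points of each index. To see this, compose it with a diffeomorphism that carries small isothermal discs onto Morse charts, and multiply by a positive constant.

Fix an adapted $f$. Put $\gamma(p)=0$ at the critical points outside $S$, and let $D_p=\{|z|\le1\}$. Since $Z$ does not depend on the data, we may choose them so that
\begin{gather*}
K=-2\log|z-\zeta|\ \text{ on }D_p\times D_p,\qquad K=0\ \text{ on }D_p\times D_{p'}\quad(p\ne p'),\\
h_i=e^{Tf}h_i^0,\qquad h_i^0\,dV_g=|z|^{2\gamma_i(p)}d^2z\ \text{ on }D_p .
\end{gather*}
Here $T$ is a large number, and $K$ and $h_i^0$ do not depend on it. For $0\le s\le1$, let $F_\lambda^s$ be the map \eqref{F} with the weights multiplied by $s$ outside $\bigcup D_p$.

We also define \emph{model maps} on $C(\overline B_1,\R^n)$ by
\begin{equation}\label{model}
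\nu_i=\lambda_i|z|^{2\gamma_i}e^{Tq+u_i}d^2z,\qquad
F_\lambda^{q,\gamma}(u)_i=-2\sum_ja_{ij}\int_{B_1}\log|z-\zeta|\,d\nu_j(\zeta),
\end{equation}
where $(q,\gamma)$ is one of the pairs $(q_p,\gamma(p))$. For each of these maps, $\nu$ and $m$ denote its own measures and their total masses. Let $M'$ be the complement of the discs $\{|z|<1/2\}$, taken in $M$ or in $\overline B_1$ as appropriate. Fix a small $\eps_1=\eps_1(A)>0$. A fixed point is \emph{localized} if $|m|\le R$ and $|\nu|(M')\le\eps_1$.

\begin{lemma}\label{localized}
For every sufficiently large $T$ the following hold.
\begin{enumerate}
\item[(i)] Every fixed point of $F_\lambda^1$ with $|m|\le R$ is localized.
\item[(ii)] The localized fixed points of the maps $F_\lambda^s$ and $F_\lambda^{q,\gamma}$ are bounded on $M'$, uniformly in $s$ and $\lambda$. Lemma \ref{compact} holds for sequences of them, with $\sigma\in\N^n+\Sigma(\gamma)$ in the case of a model map.
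\end{enumerate}
\end{lemma}

\begin{proof}
If $X$ vanishes on $S$, then $X\log h_i^0$ is bounded. So for $|m|\le R$, \eqref{global} gives
\begin{equation}\label{drift}
\sum_i\kappa_i\int Xf\,d\nu_i\le\frac{C(X,R)}T,
\end{equation}
with a constant independent of $T$ and $\lambda$. Taking $X=\nabla f$ proves (i).

For (ii), take $X=\xi\nabla f$, where $\xi\ge0$ is supported in the interiors of the $D_p$ and equals $1$ on $\{|z|\le3/4\}$. Then \eqref{drift} holds for all $s$, and for the model maps. So for large $T$, each annulus $\{1/4\le|z|\le3/4\}$ has mass at most $\eps_1$. Hence every point of $M'$ has a fixed neighbourhood of mass at most $\eps_1$.

As before, $\lambda$ is bounded by Jensen's inequality. If $\eps_1$ is small, \eqref{BMineq} bounds $e^{u_i}$ in $L^2$ near $M'$. The weights are bounded there, so the fixed point equation bounds $u$ near $M'$. On the discs $\{|z|<3/4\}$ our sequences are admissible, and the proof of Lemma \ref{compact} applies.
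\end{proof}

Fix such a $T$. By (ii), localized fixed points satisfy $|\nu|(M')\le C|\lambda|$. So for $|\sigma|<R$ and small $\eta$ we can define, as in Section 4,
\[
c^{q,\gamma}(\sigma)=\ind\big(F_\lambda^{q,\gamma},\{|m-\sigma|<\eta,\ |\nu|(M')<\eps_1\}\big),
\qquad|\lambda|\text{ small}.
\]
Put $Z^{q,\gamma}=\sum_{|\sigma|<R}c^{q,\gamma}(\sigma)x^\sigma$. Given $A$, $R$ and $T$, this finite sum depends only on $q$ and $\gamma$. Its constant term is $1$. Indeed, fixed points of small mass are uniformly bounded by \eqref{BMineq}, so for $\sigma=0$ we may deform $\lambda$ to $0$, where the map is zero.

\begin{proposition}\label{factor}
We have $Z\equiv\prod_pZ^{q_p,\gamma(p)}$, the product being over the critical points of $f$.
\end{proposition}

\begin{proof}
Let $\sigma\in\mathcal M$ with $|\sigma|<R$. Take $\eta$, and then $|\lambda|$, small. By Lemma \ref{localized}(ii), the index of $F_\lambda^s$ on $\{|m-\sigma|<\eta,\ |\nu|(M')<\eps_1\}$ does not depend on $s$. By (i), it equals $c(\sigma)$ at $s=1$.

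At $s=0$, both the map and the open set depend only on the restriction of $u$ to $\bigcup D_p$. By commutativity, the index equals that of the induced map on $\prod_pC(D_p,\R^n)$. By our choice of data, the induced map is the product of the model maps with parameters $e^{Tf(p)}\lambda$. Its fixed points in the open set are exactly the tuples of localized fixed points whose masses are close to vectors $\sigma^p\in\N^n+\Sigma(\gamma(p))$ with $\sum_p\sigma^p=\sigma$. Additivity and the product property give
\[
c(\sigma)=\sum_{\sum_p\sigma^p=\sigma}\ \prod_pc^{q_p,\gamma(p)}(\sigma^p).\qedhere
\]
\end{proof}

\begin{proposition}\label{max}
For $q=-|z|^2$ we have $Z^{q,\gamma}\equiv N_\gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1: radial solutions.} The model map commutes with rotations. By Theorem A we may compute its indices in the space of radial functions. A radial fixed point satisfies
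\begin{equation}\label{ode}
u(1)=0,\qquad ru'(r)=-2A\,\nu(B_r).
\end{equation}
So radial fixed points of bounded mass are uniformly bounded away from the origin. The proof of Lemma \ref{compact} therefore applies to them, with $\sigma\in\Sigma(\gamma)$, for any bound on the mass and for $T$ in any bounded interval. Consequently we may drop the condition on $|\nu|(M')$ and deform $T$ to $0$.

Write $\Phi_\lambda$ for the radial model map with $T=0$. For $\sigma\in\Sigma(\gamma)$, let
\[
b(\sigma)=\ind\big(\Phi_\lambda,\{|m-\sigma|<\eta\}\big),
\]
with $\eta$ and then $|\lambda|$ small. Put $b=0$ outside $\Sigma(\gamma)$. Then $b(\sigma)=c^{q,\gamma}(\sigma)$ for $|\sigma|<R$, and $b(0)=1$.

For a fixed point of $\Phi_\lambda$, the divergence theorem gives $\int(2\mu_i+ru_i')\,d\nu_i=2\pi\lambda_i$. Multiply by $\kappa_i$, sum over $i$ and use \eqref{ode}. This gives the exact identity
\begin{equation}\label{exact}
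Q_\gamma(m)=2\pi\sum_i\kappa_i\lambda_i .
\end{equation}

\emph{Step 2: anti-invariance.} Let $b(\sigma)\ne0$ and fix $i$. We claim that
\begin{equation}\label{anti}
b(s_i\cdot\sigma)=-b(\sigma).
\end{equation}
Consider the fixed points with $|m_j-\sigma_j|\le1$ for all $j\ne i$. By \eqref{line} and \eqref{exact}, they satisfy $|m|\le R'$ and $\lambda_i<R'$, for some $R'$ independent of $\lambda$. Choose $\eta<1$ so small that any $\tau\in\Sigma(\gamma)$ with $|\tau|\le R'$ and $|\tau_j-\sigma_j|\le\eta$ for all $j\ne i$ lies on the line $\sigma+\R e_i$. By Lemma \ref{poho} and \eqref{line}, such a $\tau$ is $\sigma$ or $s_i\cdot\sigma$. Let
\[
U=\{|m_j-\sigma_j|<\eta\text{ for all }j\ne i\}.
\]

Fix $\lambda_j=\theta$ for $j\ne i$, and let $\lambda_i$ run through $[\theta,R']$. If $\theta>0$ is small, Lemma \ref{compact}(a) shows that no fixed point lies on $\partial U$ during this homotopy. By Lemma \ref{compact}(b), the fixed points in $U$ form a compact set. At $\lambda_i=R'$ there are none. Hence the index on $U$ is also zero at $\lambda_i=\theta$.

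For small $\theta$, this last index is the sum of $b$ over the set $\{\sigma,s_i\cdot\sigma\}$. Since $b(\sigma)\ne0$, the two points are distinct and \eqref{anti} holds.

\emph{Step 3: conclusion.} From $b(0)=1$ and \eqref{anti} we get $b(w\cdot0)=(-1)^{\ell(w)}$ for all $w\in W$. Conversely, let $b(\sigma)\ne0$ and $\sigma\ne0$. Choose $i$ as in \eqref{fast}. By \eqref{anti}, $b(s_i\cdot\sigma)\ne0$, so $s_i\cdot\sigma\ge0$. By \eqref{reflection}, $|s_i\cdot\sigma|\le|\sigma|-\mu_i$. After finitely many such steps we reach $0$, so $\sigma\in W\cdot0$. Thus $\sum b(\sigma)x^\sigma=N_\gamma$.
\end{proof}

\section{The proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) were proved in Section 4. By Proposition \ref{sum}, it remains to show that $Z$ is the right side of \eqref{formula}.

Take an adapted Morse function with $n_0$ minima, $n_1$ saddles and $n_2$ maxima. By creating a cancelling pair of critical points, we obtain two further adapted functions, for which these numbers are $(n_0+1,n_1+1,n_2)$ and $(n_0,n_1+1,n_2+1)$. Given $R$, choose one $T$ that is large enough for all three functions. Let $Z_{\min}$ and $Z_{\rm sad}$ be the factors at a minimum and at a saddle, with $\gamma=0$. Propositions \ref{factor} and \ref{max} give
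\[
Z\equiv Z_{\min}^{n_0}\,Z_{\rm sad}^{n_1}\,N_0^{\,n_2-|S|}\prod_{p\in S}N_{\gamma(p)},
\]
and the corresponding formulas for the other two functions. All the factors have constant term $1$, so they are invertible. Comparing the three formulas, we find
\[
Z_{\min}Z_{\rm sad}\equiv1,\qquad Z_{\rm sad}N_0\equiv1 .
\]
Since $n_0-n_1+n_2=\chi(M)$, it follows that $Z\equiv N_0^{\chi(M)-|S|}\prod_{p\in S}N_{\gamma(p)}$. As $R$ is arbitrary, the two series are equal.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{integer} and \ref{existence}]
Here $\mathcal M=\N^n$, so $\Gamma$ is the set where some $\rho_i$ is an integer, and $d_k=\sum_{\sigma\le k}c(\sigma)$. Hence $\sum d_kx^k=Z/\prod_i(1-x_i)$. The Weyl--Kac formulas \cite[\S10.4]{Kac} state that
\[
N_0=\prod_{\alpha>0}(1-x^\alpha)^{\mult\alpha},\qquad N_\gamma=N_0\,\ch_\gamma\quad(\gamma\in\N^n).
\]
This proves Corollary \ref{integer}. If $\chi(M)\le0$, the generating function is $\prod_i(1-x_i)^{\chi(M)-1}$ times a series with nonnegative coefficients and constant term $1$. This proves Corollary \ref{existence}.
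\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Now $G$ is the Dirichlet Green function, and the allowed kernels are $4\pi G$ plus a smooth symmetric function. Each boundary circle has a collar that is conformally a flat cylinder, with coordinate $z$ and boundary $\{\operatorname{Im}z=0\}$. By reflection, near a boundary point
\[
K(z,\zeta)=-2\log|z-\zeta|+2\log|z-\bar\zeta|+\text{a smooth function}.
\]
So \eqref{global} holds, with a bounded kernel, for vector fields tangent to $\partial M$. We require an adapted $f$ to be a positive multiple of $\operatorname{Im}z$ near the boundary. Then $n_0-n_1+n_2=\chi(M)$ still holds. Only two points in the preceding proofs need a new argument.

\emph{There are no atoms on $\partial M$ in Lemma \ref{compact}.} Put a given boundary point at $z=0$, and take $X=\xi(|z|/r)z$ as in Lemma \ref{poho}. This field is tangent to the boundary. When $|z|,|\zeta|<r$, the contributions of the two logarithms cancel, so $(X_z+X_\zeta)K=O(r)$. Elsewhere this kernel is $O(r/t)$, where $t$ is the larger of the distances from the two points to $0$. Let $k\to\infty$ and then $r\to0$ in \eqref{global}. We get $2\sum_i\kappa_i\nu_i(\{0\})=0$. By \eqref{BMineq}, $u^k$ is then bounded near $\partial M$, and the rest of the proof of Lemma \ref{compact} is unchanged.

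\emph{Lemma \ref{localized}(i) holds for small $|\lambda|$.} This is the only case that we used. Fix a large $T$, and let $\nu$ be a limit of the measures of fixed points with $|m|\le R$, as $\lambda\to0$. Then $\nu$ is purely atomic. Its atoms outside $S$ have mass at least $1$, so there are at most $R$ of them. We must show that none lies in $M'$.

Apply \eqref{drift} to $\nabla f$ multiplied by a defining function of $\partial M$. It shows that an atom in $M'$ must lie in a collar, at height $\operatorname{Im}z\le C_0/T$, where $C_0$ is independent of $T$. Suppose that there is one, and translate so that it lies on the imaginary axis. Given $L>2$, we can choose
\[
2C_0/T\le r\le2C_0(2L)^R/T
\]
so that no atom lies in $\{r\le|z|\le Lr\}$. Take $X=\xi(|z|/r)z$ again, and note that $Xf\ge0$. Passing to the limit in \eqref{global}, we obtain
\[
2\min_i\kappa_i\le2\sum_i\kappa_i\nu_i(\{|z|<r\})\le C(r+1/L),
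\]
with $C$ independent of $T$ and $L$. This is false if first $L$ and then $T$ are chosen large.

With these two facts, Sections 4 and 5 and the proofs above apply without further change.
\end{proof}

\section{Appendix}

We prove the holonomy estimate used in Proposition \ref{quant}. It rests on the classical zero curvature form of the Toda system.

Let $A_J$ be a Cartan matrix of finite type. Take the complex semisimple Lie algebra with Chevalley generators $E_j,F_j,H_j$ ($j\in J$) satisfying
\[
[H_j,E_i]=a_{ij}E_i,\qquad[H_j,F_i]=-a_{ij}F_i,\qquad[E_i,F_j]=\delta_{ij}H_j .
\]
Let $\mathsf G$ be the corresponding compact simply connected group. We realize it as a group of unitary matrices, with $F_j=E_j^*$. For $y\in\R^J$, put
\[
\ee(y)=\exp\Big(2\pi\sqrt{-1}\sum_jy_jH_j\Big).
\]
The group $W_J$ acts linearly on $\R^J$ by $s_iy=y-(A_Jy)_ie_i$. We use two standard facts \cite[Chapters IV and V]{BtD}:
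\begin{itemize}
\item $\ee(y)$ is central if and only if $A_Jy\in\Z^J$;
\item $\ee(y)$ and $\ee(y')$ are conjugate if and only if $y\in W_Jy'+\Z^J$.
\end{itemize}

\begin{lemma}\label{holonomy}
Let $B^1,\dots,B^l$ be discs whose closures are disjoint and contained in a disc $B^0$. Put $\Omega=\overline{B^0}\setminus\bigcup_{a\ge1}B^a$. For a smooth map $v:\Omega\to\R^J$, define the flux vectors
\[
y^a=-\frac1{4\pi}A_J^{-1}\int_{\partial B^a}\frac{\partial v}{\partial r}\,ds,\qquad0\le a\le l,
\]
where $r$ is the distance from the centre of $B^a$. Then there are $g_1,\dots,g_l\in\mathsf G$ such that, with the product taken in a suitable order,
\[
\Big\|\ee(y^0)-\prod_{a\ge1}g_a\ee(y^a)g_a^{-1}\Big\|
\le C\int_\Omega|\Delta v+4\pi A_Je^v|+C\sum_j\int_{\partial\Omega}e^{v_j/2}ds .
\]
Here $e^v=(e^{v_j})_{j\in J}$, the norm is the operator norm, and $C$ depends only on $A_J$.
\end{lemma}

\begin{proof}
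Put $\psi=A_J^{-1}v$, $\Psi=\sum\psi_jH_j$ and $\Theta=\sqrt\pi\sum e^{v_j/2}E_j$. Then $[\Psi,E_j]=v_jE_j$, so
\[
\Theta_{\bar z}=\tfrac12[\Psi_{\bar z},\Theta],\qquad
(\Theta^*)_z=-\tfrac12[\Psi_z,\Theta^*],\qquad
[\Theta,\Theta^*]=\pi\sum_je^{v_j}H_j .
\]
The form
\[
\omega=\big(\tfrac12\Psi_z+\Theta\big)dz-\big(\tfrac12\Psi_{\bar z}+\Theta^*\big)d\bar z
\]
takes values in the Lie algebra of $\mathsf G$. By the three identities above, the connection $d+\omega$ has curvature
\[
\mathcal F=-\frac14\sum_j\big(\Delta\psi_j+4\pi e^{v_j}\big)H_j\,dz\wedge d\bar z .
\]
Thus $|\mathcal F|\le C|\Delta v+4\pi A_Je^v|$.

The part of $\omega$ that involves $\Psi$ is $\frac{\sqrt{-1}}2*d\Psi$. It takes values in an abelian subalgebra, and its holonomy around $\partial B^a$ is $\ee(y^a)$. Parallel transport is unitary. So by Duhamel's formula, the holonomy of $\omega$ around $\partial B^a$ differs from $\ee(y^a)$ by at most $C\sum_j\int_{\partial B^a}e^{v_j/2}ds$.

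The holonomy of a unitary connection around a square differs from the identity by at most the integral of $|\mathcal F|$ over the square. To see this, choose a gauge in which the connection form vanishes along the bottom side and along the vertical segments, and integrate the curvature upwards. By subdivision, the same bound holds for any piecewise smooth topological disc. Cut $\Omega$ into such a disc along $l$ arcs joining $\partial B^0$ to the inner circles. It follows that the holonomy around $\partial B^0$ is within $\int_\Omega|\mathcal F|$ of a product of conjugates of the holonomies around the inner circles. Combining these estimates proves the lemma.
\end{proof}

\end{document}
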